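# The parity conjecture and the rank zero Bloch–Kato conjecture for Hilbert modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $p$-parity conjecture for every cuspidal Hilbert eigenform of even weights and trivial central character, over every totally real field and at every prime $p$. We also prove that its Bloch–Kato Selmer group vanishes at every prime when the central $L$-value is nonzero. The main tool is level raising with uniformly bounded errors, as in Sweeting's work on $\mathrm{GSp}_4$.

## 1. Introduction

Let $F$ be a totally real field of degree $d$, with absolute Galois group $\Gamma_F$. A *Hilbert form* means a cuspidal automorphic representation $\pi$ of $\mathrm{PGL}_2(\mathbb A_F)$ whose archimedean components are discrete series, of even weights $k=(k_\sigma)$. Put $r(\pi)=\operatorname{ord}_{s=1/2}L(s,\pi)$.

Let $E_0$ be a coefficient field, which we enlarge freely, and let $\lambda\mid p$ be a prime of $E_0$. Let $(\rho,V)=V_{\pi}$ be the $\lambda$-adic representation attached to $\pi$, normalized so that its determinant is the cyclotomic character $\varepsilon$. Let $T\subset V$ be a stable lattice. The group $H^1_f(F,V/T)$ is defined by the images of the local groups $H^1_f(F_v,V)$. Bloch and Kato [BK] predict that $\dim H^1_f(F,V)=r(\pi)$.

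**Theorem A.** *For every $F$, $\pi$ and $\lambda$,*
$$\dim H^1_f(F,V)\equiv r(\pi)\pmod 2 .$$

**Theorem B.** *Let $\pi$ be any Hilbert form.*

1. *If $L(\frac12,\pi)\neq0$, then $H^1_f(F,V)=0$ for every $\lambda$, and $H^1_f(F,V/T)=0$ for all but finitely many $\lambda$.*
2. *Let $K/F$ be a CM quadratic extension and $\chi$ a finite order character of $K^\times\mathbb A_F^\times\backslash\mathbb A_K^\times$. If $L(\frac12,\pi_K\otimes\chi)\ne0$, the same conclusions hold for $V\otimes\chi$ over $K$.*

Both theorems allow $p=2$, any ramification of $p$ in $F$, any level, reducible residual representations, and complex multiplication. In particular, a modular elliptic curve $A/F$ with $L(A,1)\ne0$ has finite Mordell–Weil and Tate–Shafarevich groups, whether or not it has CM.

### Previous results

*Parity.* Nekovář treated parallel weight two for odd $p$, ordinary forms of parallel weight under further hypotheses, and $F=\mathbb Q$ at non-Eisenstein primes [N06, N13, N18]. Elliptic curves over $\mathbb Q$ were completed in [DD]. Johansson and Newton [JN] treated many finite slope forms when $p$ is totally split in $F$.

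The strongest result I know in general weight is due to Burungale, Kobayashi, Nakamura and Ota [BKNO]. It proves Theorem A when $p$ is odd, $p$ is totally split in $F$, and the residual representation is irreducible. Theorem A removes all three hypotheses. The recent paper [GJS] gives relative results for Panchishkin representations of $\Gamma_{\mathbb Q}$ under Iwasawa-theoretic assumptions.

*Rank zero.* Over $\mathbb Q$ the vanishing of $H^1_f(\mathbb Q,V)$ is Kato's theorem [Ka]. Parallel weight two was treated by Nekovář [N12], following Kolyvagin–Logachev, Bertolini–Darmon [BD] and Longo [Lo]. His level-raising argument needs a Galois element with one eigenvalue $\pm1$ and the other of infinite order. For a CM elliptic curve no such element exists when $p$ is nonsplit in the CM field.

In higher weight there are results, under hypotheses on $p$ and the residual representation, in the following cases:

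- ring class twists over $\mathbb Q$ [Chi];
- ordinary forms of parallel weight [Wan];
- real quadratic fields [LoZ];
- weight $(2,4)$ over real quadratic fields, as a by-product of [Sw].

### Method

Sweeting [Sw] builds ramified classes modulo $\lambda^m$ by raising the level at an auxiliary prime $q$. She replaces multiplicity one by the "typic" structure of cohomology, accepting errors that are bounded independently of $m$ and $q$. (Bounded errors also appear in [N12].) She handles the places above $p$ by a compactness argument based on [Li]. We use this strategy in §§3–5.

Our main change is to take $q$ with Frobenius a complex conjugation, and to divide the Shimura curve by the Atkin–Lehner involution at $q$. Frobenius then splits the residue sequence at $q$. Such primes exist for every $\pi$ and $\lambda$.

For Theorem A we work over quadratic extensions in which the places above $p$ split. There, Selmer parity is constant in arbitrary $p$-adic families (§6), so no comparison of local constants at $p$ is needed. Every $\pi$ lies in a family with a convenient weight two form (§7), and Theorem B lets us descend to $F$ (§8).

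## 2. Notation and quoted results

Let $E=E_{0,\lambda}$, with integers $O$ and uniformizer $\varpi$. Write $O_n=O/\varpi^n$ and $T_n=T/\varpi^n$. Frobenius elements are arithmetic.

**(F1) Galois representations** [Ca, Ta, Sk, Bl]. The representation $V$ is absolutely irreducible. At good primes $v$, the trace of $\mathrm{Frob}_v$ is the eigenvalue $a_v$ of the Hecke operator $\mathsf T_v$. It is de Rham above $p$, with Hodge–Tate weights $k_\sigma/2$ and $1-k_\sigma/2$. At every finite place it satisfies local-global compatibility and is pure of weight $-1$.

Hence, for a finite extension $F'/F_v$ and a finite order twist $W$ of $V|_{\Gamma_{F'}}$, we have $H^0(F',W)=H^2(F',W)=0$. Also $H^1(F',W)=0$ if $v\nmid p$, and $H^1_f(F',W)=H^1_g(F',W)$ if $v\mid p$.

**(F2) Quadratic twists.** Let $w(\pi)=(-1)^{r(\pi)}$. If a quadratic character $\eta$ is trivial at the finite places where $\pi$ ramifies, then
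$$w(\pi\otimes\eta)=w(\pi)\,\eta_\infty(-1).$$
If $\pi$ has odd conductor exponent at $v_0$, taking $\eta_{v_0}$ unramified and nontrivial instead changes this sign. By [FH, Theorem B], infinitely many $\eta$ with prescribed components at a given finite set of places have $r(\pi\otimes\eta)\le1$.

**(F3) Shimura curves.** Let $G$ be the adjoint group of a quaternion division algebra over $F$ that is split at exactly one real place. Call $U=\prod U_v\subset G(\mathbb A_f)$ *small* if some $U_v$ is torsion-free. The projective Shimura curve $X/F$ has
$$X(\mathbb C)=G(F)\backslash(\mathbb C\setminus\mathbb R)\times G(\mathbb A_f)/U .$$
Write $\bar X=X_{\bar F}$. For small $U$, a $U_p$-module defines an étale sheaf on $X$, whose sections satisfy $f(z,xu)=u_p^{-1}f(z,x)$.

Put $W_k=\bigotimes_\sigma \mathrm{Sym}^{k_\sigma-2}\otimes\det^{1-k_\sigma/2}$. By [Ca], $H^1(\bar X,W_k(1))\otimes\bar{\mathbb Q}_p$ is a direct sum of representations $V_{\pi'}$, on which $\mathsf T_v$ acts by $a_v(\pi')$. Here $\pi'$ has weight $k$ and its transfer to $G$ has $U$-fixed vectors. The sheaf $W_k$ is de Rham at all places above $p$ [LZ]. So the cohomology of any open subcurve with coefficients in $W_k$ is de Rham [DLLZ, Theorem 1.1]. By duality, the same holds with compact supports.

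**Lemma 2.1.** *Let $\mathfrak r\nmid p$ be a prime with $U_{\mathfrak r}$ hyperspecial, and put $e=\mathsf T_{\mathfrak r}^2-(N\mathfrak r+1)^2$. Then $e$ kills $H^0(\bar X,M)$ and $H^2(\bar X,M)$ for every finite $O[U_p]$-module $M$. For a lattice $M$, it kills $H^2(\bar X,M)$ and the torsion of $H^1(\bar X,M)$.*

*Proof.* For $H^0$, pull back to a level where $M$ is constant. The set of geometric components is a quotient of $\mathbb A_f^\times/\mathbb A_f^{\times2}$, so $\mathsf T_{\mathfrak r}$ acts as $N\mathfrak r+1$ times an involution. Poincaré duality gives the statement for $H^2$. For lattices, pass to the limit, and note that $H^1(\bar X,M)[\varpi^n]$ is a quotient of $H^0(\bar X,M/\varpi^n)$. ∎

The eigenvalue $e(\pi)=a_{\mathfrak r}^2-(N\mathfrak r+1)^2$ is nonzero by purity.

## 3. Three lemmas on Galois modules

In §§3–5 we fix $\pi,K,\chi$ as in Theorem B(2). Let $K_\chi/K$ be the extension cut out by $\chi$. It is Galois and solvable over $F$.

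A *harmless constant* is a nonzero element of $O$ that depends only on $\pi,K,\chi,\lambda,T$ and is a unit for all but finitely many $\lambda$.

**Lemma 3.1.** *Fix a complex conjugation $c_0$. There are $z_0,g_0\in\Gamma_{K_\chi}$ such that $\rho(z_0)$ is a scalar $u$, and both $u-1$ and*
$$D=\det\big(\rho(c_0g_0c_0g_0^{-1})-1\big)$$
*are harmless.*

*Proof.* Suppose $\pi$ has no CM. We use the large image theorem [N12, Theorem B.5.2]. It says that $\rho(\Gamma_F)$ contains an open subgroup of the scalars $\mathbb Z_p^\times$, and that $V$ is irreducible on every open subgroup. For almost all $\lambda$, the image contains a conjugate of the perfect group $\mathrm{SL}_2(\mathbb Z_p)$, and hence so does $\rho(\Gamma_{K_\chi})$. This gives $z_0$, with $u=-1$ for almost all $\lambda$.

In an eigenbasis for $c_0$ we have $D=-4bb'/\varepsilon(g_0)$, where $b,b'$ are the off-diagonal entries of $\rho(g_0)$. A group is not the union of two proper subgroups. So irreducibility gives a $g_0$ with $bb'\neq0$. For almost all $\lambda$ the same argument applies modulo $\varpi$.

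Suppose instead that $V=\mathrm{Ind}_M^F\psi$, and put $N=[K_\chi:F]$. The transfer of $\sigma\in\Gamma_F$ to $\Gamma_M^{\rm ab}$ acts on $V$ as the scalar $\pm\varepsilon(\sigma)$. As $\varepsilon(\Gamma_F)$ has index at most $d$ in $\mathbb Z_p^\times$, the $2N$-th power of a suitable such element serves as $z_0$.

The Hecke character $\psi^{c_0}/\psi$ has infinite order. Fix two primes of $M$, of different residue characteristics, at which its $N$-th power takes an algebraic value different from $1$. Let $g_0$ be the $N$-th power of Frobenius at one of them that does not divide $p$. The eigenvalues of $\rho(c_0g_0c_0g_0^{-1})$ are $(\psi^{c_0}/\psi)(g_0)^{\pm1}$, so $D$ is harmless. ∎

For each complex conjugation $c$, write the rank one endomorphism $1+\rho(c)$ as $t_c\otimes\ell_c$, with $t_c\in T$ and $\ell_c\in\mathrm{Hom}(T,O)$. The next lemma is a quantitative form of [BLR]. It replaces the typic modules of [Sc, Sw].

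**Lemma 3.2.** *Let $N$ be an $O_m[\Gamma_F]$-module on which $g+\varepsilon(g)g^{-1}=\operatorname{tr}\rho(g)$ for all $g$. Let $y\in N$ be fixed by some $\sigma$ with $\rho(\sigma)\equiv\rho(c)\pmod{\varpi^m}$. Then there is a $\Gamma_F$-map $j:T_m\to N$ with $j(t_c)=4D^2y$.*

*Proof.* Let $*$ be the anti-involution of $O[\Gamma_F]$ with $g^*=\varepsilon(g)g^{-1}$. Then $x+x^*=\operatorname{tr}\rho(x)$ on $N$ for all $x$. Let $J=\ker(\rho:O[\Gamma_F]\to\mathrm{End}\,T)$.

Let $x\in J$ and $a\in O[\Gamma_F]$. On $N$ we have $x^*=-x$ and $(xa)^*=-xa$, so $xa=a^*x$. Computing $xab$ in two ways gives $a^*b^*x=b^*a^*x$. So every additive commutator kills $JN$.

Take $\omega=c_0g_0-g_0c_0$. Then $\det\rho(\omega)$ is a unit times $D$, and $2\omega^*\omega=\operatorname{tr}\rho(\omega^*\omega)=2\det\rho(\omega)$ on $N$. Hence $2D\cdot JN=0$.

The determinant of the four vectors $1,\rho(c_0),\rho(g_0),\rho(c_0g_0)$ in $\mathrm{End}\,T\cong O^4$ is $\pm\det\rho(\omega)$. Thus $D\cdot\mathrm{End}\,T\subset\rho(O[\Gamma_F])$. For $t\in T$, choose $x_t$ with $\rho(x_t)=D\,t\otimes\ell_c$, and set $j(t)=2Dx_ty$. This is well defined, linear and equivariant. We may take $x_{t_c}\in D(1+\sigma)+\varpi^mO[\Gamma_F]$, which gives $j(t_c)=4D^2y$. ∎

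Put $T'=\mathrm{Hom}(T,O(1))\otimes\chi$. A class in $H^1(K_v,T'_m)$ is an extension of $T_m$ by $O_m(1)\otimes\chi$.

For each $v\mid p$, suppose given a finite extension $K'_v/K_v$ and a bounded interval. Call such a class *admissible* if, over $K'_v$, the extension is a subquotient of a lattice in a semistable representation with Hodge–Tate weights in that interval. For $v\nmid p$, call every class admissible. The following is Sweeting's compactness argument [Sw, §1.6].

**Lemma 3.3.** *Fix $v$ and $n$. For all large $m$, every admissible class in $H^1(K_v,T'_m)$ reduces modulo $\varpi^n$ into the image of $H^1_f(K_v,T')$.*

*Proof.* The admissible classes form an inverse system of finite sets. So their images at level $n$ stabilize to the image of the inverse limit. It suffices to show that this limit lies in $H^1_f(K_v,T')$.

For $v\nmid p$ this is automatic by (F1). For $v\mid p$ we use Liu's theorem [Li]: a lattice is semistable if all its reductions are subquotients of semistable lattices with weights in a fixed interval. Thus the limit lies in $H^1_g$, which equals $H^1_f$ by (F1). ∎

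## 4. Ramified classes

### 4.1. The period

Let $\mathcal T=K^\times/F^\times$, viewed as a torus over $F$. Since $L(\frac12,\pi_K\otimes\chi)\ne0$, Waldspurger's theorem ([Wal]; [YZZ, Theorems 1.3 and 1.4]) gives a quaternion algebra $B\supset K$ such that $\pi$ transfers to $G=B^\times/F^\times$ and has a nonzero $\chi$-period along $\mathcal T$. The algebra $B$ is totally definite, because discrete series of $\mathrm{PGL}_2(\mathbb R)$ have no $\mathrm{SO}(2)$-invariant vector.

Concretely, we obtain the following data over $E_0$:

- a small level $U$;
- a Hecke eigenfunction $\varphi_\infty:G(\mathbb A_f)/U\to W_k$ belonging to $\pi$, with $\varphi_\infty(\gamma x)=\gamma\varphi_\infty(x)$ for $\gamma\in G(F)$;
- a $\mathcal T$-invariant linear form $\ell$ on $W_k$.

They satisfy
$$P=\sum_{t\in\mathcal T(F)\backslash\mathcal T(\mathbb A_f)/U_{\mathcal T}}\chi(t)\,\ell(\varphi_\infty(t))\ne0,\qquad U_{\mathcal T}=U\cap\ker\chi .$$

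Put $\varphi(x)=x_p^{-1}\varphi_\infty(x)$. This function is left $G(F)$-invariant, satisfies $\varphi(xu)=u_p^{-1}\varphi(x)$, and has the same period $P$. Choose a $U_p$-stable lattice $L\subset W_k\otimes E$, coming from one fixed $O_{E_0}$-lattice for almost all $\lambda$. After rescaling at finitely many $\lambda$, the function $\varphi$ takes values in $L$, we have $\ell(L)\subset O$, and $P$ is harmless.

Fix a finite set $S_0$ of primes outside which $K$ and $\chi$ are unramified and $U_v$ is hyperspecial and contains $\mathcal T(O_{F_v})$. Let $S=S_0\cup\{v\mid p\}$. Choose $\mathfrak r\notin S$ from among two fixed primes of different residue characteristics. Then $e(\pi)$ is harmless.

Call $q\notin S\cup\{\mathfrak r\}$ a *$(c,m)$-prime* if a Frobenius element $\sigma$ at $q$ agrees with the complex conjugation $c$ on $K$ and on $T_m$. Then $q$ is inert in $K$, and
$$a_q\equiv0\equiv Nq+1\pmod{\varpi^m}.\tag{1}$$
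Restriction to inertia, together with the tame character, defines a residue map $\partial_q:H^1(K,T'_m)\to\mathrm{Hom}(T_m,O_m)$.

**Proposition 4.1.** *Put $C=8D^2e(\pi)^3P$. The data defining admissibility can be chosen independently of $c,m,q$ so that the following holds. For every $(c,m)$-prime $q$ there is $\kappa\in H^1(K,T'_m)$ such that:*

1. *$\kappa$ is unramified outside $S\cup\{q\}$;*
2. *$\kappa$ is admissible at the places above $S$;*
3. *$\partial_q\kappa$ is $c$-invariant, and $\partial_q\kappa(t_c)=\pm C$.*

The rest of this section proves the proposition.

### 4.2. The curve and its CM points

Let $B'\supset K$ be obtained from $B$ by changing the invariants at $q$ and at one real place. Let $G'$ be its adjoint group. Consider the Shimura curves for $G'$ whose level at $q$ is the *whole* compact group $G'(F_q)$.

The Čerednik–Drinfeld theorem ([BZ], [Va]; see [N12, §1]) gives an algebra isomorphism $B'\otimes\mathbb A_f^q\cong B\otimes\mathbb A_f^q$ and an equivariant isomorphism of towers over $F_q$:
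$$X_{U^qG'(F_q)}^{\rm an}\cong G(F)\backslash\big(\Omega\times G(\mathbb A_f^q)/U^q\big).\tag{2}$$
Here $\Omega$ is Drinfeld's half-plane. In the usual statement the level at $q$ has index two in $G'(F_q)$, and the descent to $F_q$ is twisted by the Atkin–Lehner involution. We have divided by that involution, so (2) has no twist.

Let $z\in\mathbb C\setminus\mathbb R$ be a fixed point of $\mathcal T(F)$. By an inner change of the identification of algebras, we may assume that the point $[z,1]$ of the tower corresponds to some $[z_q,1]$.

This point is fixed by $\mathcal T(F)\subset G'(\mathbb A_f^q)$. So each $t\in K^\times$ is an adelic scalar times an element of $B^\times$ fixing $z_q$. Taking $t\notin F$ of nonzero trace and comparing traces shows that $t\in B$. Thus the identification carries $K$ into $B$. By Skolem–Noether we may assume that this is the original embedding.

From now on $X$ is the curve of level $U^qG'(F_q)$. Since $U$ is small, the groups in (2) act freely on the Bruhat–Tits tree. So $X$ has a regular semistable model $\mathcal X$ at $q$. The normalized components of its special fibre are projective lines indexed by $G(F)\backslash G(\mathbb A_f)/U$. All components, nodes and branches are rational over the residue field. The sheaf $L$ extends to $\mathcal X$, and on the special fibre it comes from a local system on the dual graph.

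The unramified torus $\mathcal T(F_q)$ fixes exactly one point of the tree, namely the vertex fixed by $U_q$. Hence:

$(*)$ For $x\in G(\mathbb A_f^q)$, the point $[z,x]$ is rational over $K_q$ and reduces to a smooth point of the component indexed by $x$.

### 4.3. Raising the level

Let $\Lambda=L/\varpi^m$ and $X^{\rm nr}=X\otimes F_q^{\rm nr}$. Let $\mathcal M$ be the module of functions $f:G(F)\backslash G(\mathbb A_f)\to\Lambda$ with $f(xu)=u_p^{-1}f(x)$ for $u\in U$.

**Lemma 4.2.** *There is an exact sequence*
$$0\to\mathcal N\to H^1(X^{\rm nr},\Lambda(1))\xrightarrow{\ \partial\ }\mathcal M^{\mathsf T_q=Nq+1}\to0,$$
*equivariant for $\sigma$ and for $\mathsf T_v$ with $v\notin S\cup\{q\}$. The element $\sigma$ acts by $Nq$ on $\mathcal N$ and trivially on $\mathcal M$.*

*Proof.* Work over the strict henselization. Let $\iota$ be the inclusion of the generic fibre, and let $\nu:\tilde Y\to Y$ be the normalization of the special fibre. Purity gives $\iota_*\Lambda=\Lambda$ and $R^1\iota_*\Lambda(1)=\nu_*\nu^*\Lambda$. The Leray spectral sequence and proper base change give an exact sequence
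$$0\to H^1(Y,\Lambda)(1)\to H^1(X^{\rm nr},\Lambda(1))\to H^0(\tilde Y,\Lambda)\to H^2(Y,\Lambda(1)).$$

The last two terms both equal $\mathcal M$. The map between them is, up to sign, the intersection matrix $\mathsf T_q-(Nq+1)$. To check this, pull back to a finite covering of the dual graph that has no loops and trivializes $\Lambda$; pullback is injective on both terms.

Finally, $H^1(Y,\Lambda)$ is the cohomology of the dual graph, on which $\sigma$ acts trivially. ∎

By (1), there is $y_0$ with $\partial y_0=\varphi \bmod\varpi^m$. Also by (1), $1+\sigma$ kills $\mathcal N$. The elements $(\mathsf T_v-a_v)y_0$ and $(\sigma-1)y_0$ lie in $\mathcal N$. Therefore $y=(1+\sigma)y_0$ satisfies
$$\partial y=2\varphi,\qquad\sigma y=y,\qquad\mathsf T_vy=a_vy\quad(v\notin S\cup\{q\}).\tag{3}$$

Put
$$\tilde H=H^1(\bar X,L(1)),\qquad H=\tilde H/\text{torsion},\qquad H_\Lambda=H^1(\bar X,\Lambda(1)).$$
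Let $\bar y\in H_\Lambda$ be the image of $y$. By Lemma 2.1, the operator $e$ induces Galois- and Hecke-equivariant maps
$$\alpha:H_\Lambda\to\tilde H/\varpi^m\to H/\varpi^m,\qquad\beta:H\to\tilde H .$$
If $\bar\beta:H/\varpi^m\to H_\Lambda$ is induced by $\beta$, then $\bar\beta\alpha=e^2$.

Let $N\subset H/\varpi^m$ be the submodule on which $\mathsf T_v=a_v$ for all $v\notin S\cup\{q\}$. By (F3) and Chebotarev's theorem, $N$ satisfies the hypothesis of Lemma 3.2. Applying that lemma to $\alpha(\bar y)$ gives a $\Gamma_F$-map $j:T_m\to H/\varpi^m$ with
$$\bar\beta j(t_c)=4D^2e(\pi)^2\,\bar y.\tag{4}$$

### 4.4. The class

The formula
$$\Delta(f)=\sum_t\chi(t)\,\ell\big((ef)(z,t)\big)$$
involves the values of a section $f$ of $L$ only on a finite $\Gamma_K$-stable set $Z$ of CM points. By Shimura reciprocity and the $\mathcal T$-invariance of $\ell$, it defines a $\Gamma_K$-map $H^0(\bar Z,L)\to O\otimes\chi^{\pm1}$. The two choices of $z$ give opposite signs. We take $z$ in §4.2 so that the sign is $+$.

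By Lemma 2.1, $\Delta$ kills global sections, both of $L$ and of $\Lambda$. So we can push out the sequence
$$0\to H^0(\bar Z,L(1))/\operatorname{im}H^0(\bar X,L(1))\to H^1_c(\bar X\setminus\bar Z,L(1))\to\tilde H\to0$$
along $\Delta$. This gives an extension $\mathcal E$ of $\tilde H$ by $O(1)\otimes\chi$. In the same way we get a compatible extension $\mathcal E_\Lambda$ of $H_\Lambda$ by $O_m(1)\otimes\chi$. Define $\kappa$ to be the class of
$$(\bar\beta j)^*\mathcal E_\Lambda\;\cong\; j^*\big((\beta^*\mathcal E)/\varpi^m\big).$$
Note that $\beta^*\mathcal E$ is a lattice, and that the displayed extension is a subquotient of $\beta^*\mathcal E\oplus T$.

*Proof of property 1.* Let $v\notin S\cup\{q\}$. By (F1) and (F3), the extension $\beta^*\mathcal E[1/p]$ splits over $K_v$. Both of its ends are unramified, so it is unramified.

*Proof of property 2.* Let $v\mid p$. Only finitely many Bernstein components have $U_v$-fixed vectors. So, by local-global compatibility, there is a finite extension $K'_v$, independent of $q$, over which $H$, $V$ and $\chi$ are semistable. Their Hodge–Tate weights are bounded in terms of $k$.

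By (F3), $\beta^*\mathcal E[1/p]$ is de Rham, hence potentially semistable. The inertia group of $K'_v$ acts on its $D_{\rm pst}$ unipotently and through a finite quotient, hence trivially. So it is semistable over $K'_v$.

*Proof of property 3.* Let $I$ be the inertia group at $q$. For $x\in H_\Lambda^I$ with lift $\tilde x\in\mathcal E_\Lambda$, the homomorphism $\tau\mapsto(\tau-1)\tilde x$ on $I$ is a multiple $\mu(x)\in O_m$ of the tame character. By definition $\partial_q\kappa=\mu\circ\bar\beta j$.

By Hochschild–Serre, $x$ comes from a $\Lambda(1)$-torsor $x'$ on $X^{\rm nr}$. Trivializing this torsor on $\bar Z$ lifts $x$ to $H^1_c$. Inertia changes the trivialization by the cocycle of $x'|_Z$.

By $(*)$, each point of $Z$ extends to a section meeting one component transversally. So the residue of $x'$ at that point is the value of $\partial x'$ on that component. Therefore
$$\mu(x)=\pm\sum_t\chi(t)\,\ell\big((e\,\partial x')(t)\big).$$
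As $\sigma$ acts trivially on $\mathcal M$, the form $\mu$ is $\sigma$-invariant. Since $\bar\beta j$ is $\Gamma_F$-equivariant, $\partial_q\kappa$ is $c$-invariant. By (3), $\mu(\bar y)=\pm2e(\pi)P$, and (4) then gives $\partial_q\kappa(t_c)=\pm C$. ∎

## 5. Proof of Theorem B

**Part (2).** The hypothesis is symmetric in $\chi$ and $\chi^{-1}$. Put $A=(V/T)\otimes\chi^{-1}$. It suffices to show that a harmless constant kills $H^1_f(K,A)$.

Any element of this group is the image of the class of a cocycle $s:\Gamma_K\to T_n\otimes\chi^{-1}$, for some $n$. The cocycle is unramified outside $S$. Choose $m\ge n$ so that Lemma 3.3 holds at all places above $S$.

Let $q$ be a $(c,m)$-prime. Let $\kappa_n$ be the reduction modulo $\varpi^n$ of the class in Proposition 4.1. Global reciprocity gives
$$\sum_v\langle\kappa_n,s\rangle_v=0 .$$
Outside $S\cup\{q\}$ both classes are unramified, so the terms vanish. Above $S$, the class $\kappa_n$ comes from $H^1_f(K_v,T')$, which is orthogonal to $H^1_f(K_v,A)$. So those terms vanish too.

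The remaining term is $\pm\partial_q\kappa(x)\bmod\varpi^n$, where $x=s(\sigma^2)\in T_n$. By property 3,
$$0=2\,\partial_q\kappa(x)=\partial_q\kappa\big((1+\rho(c))x\big)=\pm C\,\ell_c(x).$$
Hence $C(1+\rho(c))x=0$.

Let $\eta_K$ be the character of $K/F$. Apply the same argument to $\pi\otimes\eta_K$, enlarging $S$ and $m$ if necessary. This changes neither the $L$-function over $K$ nor the $\Gamma_K$-module $T$, but it replaces $\rho(c)$ by $-\rho(c)$. So $C'(1-\rho(c))x=0$ for a harmless $C'$. With $C_1=2CC'$ we obtain
$$C_1\,s(\sigma^2)=0 .$$

Let $F_m=K_\chi(T_m)$. On $\Gamma_{F_m}$, the cocycle $s$ is a $\Gamma_K$-equivariant homomorphism. Take any complex conjugation $c$ and any $h\in\Gamma_{F_m}$. By Chebotarev's theorem, $ch$ is a limit of Frobenius elements at $(c,m)$-primes. Thus
$$C_1\big(s(chc)+s(h)\big)=0 .$$

Apply this first to $c_1=g_0c_0g_0^{-1}$ and then to $c_0$. With $\gamma=c_0c_1\in\Gamma_{K_\chi}$, we get $C_1s(\gamma h\gamma^{-1})=C_1s(h)$. That is, $C_1(\rho(\gamma)-1)s(h)=0$. So $C_1D\,s$ vanishes on $\Gamma_{F_m}$, and is inflated from $\mathrm{Gal}(F_m/K)$.

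The element $z_0$ of Lemma 3.1 is central in this group and acts on the coefficients by $u$. So $u-1$ kills its cohomology. Therefore the harmless constant $(u-1)C_1D$ kills $H^1_f(K,A)$.

**Part (1).** Suppose $d$ is odd. By (F2), choose a nontrivial totally even $\eta$ with $L(\frac12,\pi\otimes\eta)\neq0$, and replace $\pi$ by its base change to the totally real field cut out by $\eta$. So we may assume $d$ is even.

Then (F2) gives a CM extension $K$ with $L(\frac12,\pi\otimes\eta_K)\ne0$. Apply part (2) with $\chi=1$. Restriction to $K$ preserves Selmer groups, and its kernel is killed by $4$. ∎

## 6. Parity in families

Let $K/F$ be a quadratic extension, of any signature, in which every place above $p$ splits. Let $S$ be a finite set of primes containing those above $p$ and those ramified in $K$. Consider:

- a complete Noetherian local domain $R$ with finite residue field of characteristic $p$;
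- a finite $R$-module $\mathbf T$ with a continuous action of $\Gamma_{F,S}$;
- a continuous character $\boldsymbol\chi:\Gamma_{K,S}\to R^\times$ that is trivial on $\mathbb A_F^\times$.

Call a continuous homomorphism $x:R\to\bar{\mathbb Q}_p$ *classical* if the localization of $\mathbf T$ at $\ker x$ is free of rank two with determinant $\varepsilon$, its fibre $V_x$ comes from a Hilbert form, and $\chi_x=x\circ\boldsymbol\chi$ has finite order.

**Proposition 6.1.** *The parity of $\dim H^1_f(K,V_x\otimes\chi_x)$ is the same for all classical $x$.*

The proof uses Nekovář's self-dual Selmer complexes [N06], with the local condition that is strict at one place of $K$ above each $v\mid p$ and relaxed at the other.

*Proof.* Put $\mathbf W=\mathbf T\otimes\mathrm{Ind}_K^F\boldsymbol\chi$. The induced module has an invariant perfect symmetric form for which its two coordinate lines are isotropic. For $v\mid p$, these lines give a $\Gamma_{F_v}$-stable decomposition $\mathbf W=\mathbf W_v^+\oplus\mathbf W_v^-$. For the other $v\in S$, set $\mathbf W_v^-=\mathbf W$. Using continuous cochains, define
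$$\mathcal C^i=C^i(\Gamma_{F,S},\mathbf W)\oplus\bigoplus_{v\in S}C^{i-1}(F_v,\mathbf W_v^-),\qquad \mathrm d(a,a')=(\mathrm da,\;a^--\mathrm da'),$$
where $a^-$ denotes restriction followed by projection. We shall prove that, for classical $x$,
$$\dim H^1(\mathcal C\otimes\mathrm{Frac}\,R)\equiv\dim H^1_f(K,V_x\otimes\chi_x)+d\pmod2.\tag{5}$$
The left side does not depend on $x$, so this suffices.

*Step 1: a finite model.* Let $R_x$ be the localization at $\ker x$, in which $2$ is invertible. Let $W$ be the fibre of $\mathbf W$ at $x$. The functor $M\mapsto\mathcal C(\mathbf W\otimes M)\otimes R_x$ on finite $R$-modules is exact. Its cohomology is finite over $R_x$ and vanishes above degree $3$. So $\mathcal C\otimes R_x$ is a perfect complex whose formation commutes with passage to the residue field. Let $Q$ be its minimal free model. Then $\operatorname{rank}Q^i=\dim H^i(\mathcal C(W))$.

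*Step 2: the pairing.* The determinant on $\mathbf T\otimes R_x$ gives, after scaling, an alternating pairing $\mathbf W\times\mathbf W\to R(1)$ that is perfect over $R_x$. After localizing, put
$$[a,b]=\tfrac12\big(a\cup b-(-1)^{|a||b|}\,b\cup a\big).$$
This is a graded antisymmetric chain map, naturally homotopic to the cup product.

For $v\mid p$, let $a^+$ be the $\mathbf W_v^+$-component of the restriction of $a$. For the other $v\in S$, let $a^+=\frac12a^-$. In both cases $\mathrm{res}_v[a,b]=[a^+,b^-]+[a^-,b^+]$.

Let $\mathcal Z$ be the complex defined like $\mathcal C$, with all coefficients equal to $R(1)$, and localized at $x$. By the Leibniz rule,
$$\big\langle(a,a'),(b,b')\big\rangle=\Big([a,b],\;[a',b^+]+(-1)^{|a|}[a^+,b']\Big)$$
is a graded antisymmetric chain map to $\mathcal Z$. Class field theory gives $H^3(\mathcal Z)=R_x$ and $H^i(\mathcal Z)=0$ for $i>3$. We obtain a chain map $\Phi:Q\otimes Q\to R_x[-3]$, antisymmetric up to homotopy. By averaging, we make it strictly antisymmetric.

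On the residue field, $\Phi$ is perfect. This is Poitou–Tate duality for Selmer complexes [N06, Theorem 6.3.4]. It applies because $W_v^+$ is Lagrangian for $v\mid p$, and the local cohomology of $W$ vanishes for $v\nmid p$.

Since $H^0(F,W)=0$, it follows that $Q=[Q^1\to Q^2]$ and that $\Phi$ pairs $Q^1$ and $Q^2$ perfectly. For $a,b\in Q^1$,
$$\Phi(a,\mathrm db)=\Phi(\mathrm da,b)=-\Phi(b,\mathrm da).$$
So the differential of $Q$ has even rank. Hence the left side of (5) is congruent to $\dim H^1(\mathcal C(W))$.

*Step 3: comparison with the Bloch–Kato condition.* The Tate pairing makes $\bigoplus_{v\mid p}H^1(F_v,W)$ a nondegenerate quadratic space. It contains three Lagrangians:

- the image $\mathcal L_0$ of $H^1(\Gamma_{F,S},W)$;
- $\mathcal L_+=\bigoplus H^1(F_v,W_v^+)$;
- $\mathcal L_f=\bigoplus H^1_f(F_v,W)$.

By (F1), the preimages of $\mathcal L_+$ and $\mathcal L_f$ in $H^1(\Gamma_{F,S},W)$ are $H^1(\mathcal C(W))$ and $H^1_f(F,W)=H^1_f(K,V_x\otimes\chi_x)$.

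Two Lagrangians lie in the same one of the two families exactly when their intersection has even codimension in each. Therefore
$$\dim(\mathcal L_0\cap\mathcal L_+)-\dim(\mathcal L_0\cap\mathcal L_f)\equiv\dim\frac{\mathcal L_+}{\mathcal L_+\cap\mathcal L_f}=\sum_{v\mid p}\dim\frac{H^1(F_v,W_v^+)}{H^1_f(F_v,W_v^+)}\pmod 2.$$
By (F1), the two dimensions in the last quotient are $2[F_v:\mathbb Q_p]$ and $[F_v:\mathbb Q_p]$. So the sum is $d$, which proves (5). ∎

## 7. Moving to weight two

Assume $F\ne\mathbb Q$, and fix a place $v_0\mid p$. Call a Hilbert form *good* if it has parallel weight two and odd conductor exponent at $v_0$.

**Proposition 7.1.** *For every Hilbert form $\pi$ there are $S$, $R$ and $\mathbf T$ as in §6 with two classical points (for $\boldsymbol\chi=1$) whose fibres are $V_\pi$ and $V_g$, where $g$ is good.*

The congruences with supercuspidal forms used here follow an idea of Scholze [Sc, §7]; see also [EP].

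*Proof.* Let $i\in\{0,1\}$ be congruent to $d$ modulo $2$. Take the quaternion algebra that is split at all finite places and at exactly $i$ real places. It is a division algebra since $F\neq\mathbb Q$. Its adjoint group gives a finite set $X_U$ if $i=0$, and a compact curve $X_U$ over $\mathbb C$ if $i=1$.

Choose a small $U$ and a lattice $L\subset W_k$ such that $\pi$ occurs in $H^i(X_U,L)$. Choose $S\supset\{v\mid p\}$ outside which $U$ is hyperspecial. Let $\mathbb T=O[\mathsf T_v:v\notin S]$, and let $e\in\mathbb T$ be as in Lemma 2.1.

*Step 1: a local character.* Let $\mathfrak P=\Pi\mathfrak J$ be the radical of the standard Iwahori order $\mathfrak J\subset M_2(F_{v_0})$, where $\Pi^2$ is a uniformizer. Let $\psi_0:F_{v_0}\to\mathbb Q_p/\mathbb Z_p$ be trivial on the maximal ideal but not on the integers. Fix $m\geq1$. For large odd $n$, the formula
$$\theta(1+x)=\psi_0\big(\operatorname{tr}(p^{1-m}\Pi^{-n}x)\big)$$
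defines a homomorphism from $1+\mathfrak P^n$ onto $p^{-m}\mathbb Z/\mathbb Z$. It is trivial on scalars, because $\operatorname{tr}\Pi^{-n}=0$.

Every nonzero multiple of $\theta$ restricts, on some subgroup $1+p^j\mathfrak P^n=1+\mathfrak P^{n'}$, to the character of a ramified simple stratum of odd level $n'$. An irreducible representation containing such a character is supercuspidal of conductor exponent $n'+2$ [BH, §§12–14 and 25.2].

Choose an open $U'\subset U$ that agrees with $U$ away from $p$, acts trivially on $L/p^m$, and has as its $v_0$-component the image of $1+\mathfrak P^n$. Let $U'$ act on
$$\mathcal A=O[\xi]/(1+\xi+\dots+\xi^{p^m-1})$$
through $\xi^{p^m\theta}$. There is an exact sequence
$$0\to\mathcal A\xrightarrow{\xi-1}\mathcal A\to O/p^m\to0.\tag{6}$$
The module $\mathcal A\otimes\bar{\mathbb Q}_p$ is the sum of the nontrivial characters factoring through $\theta$. So $H^i(X_{U'},\mathcal A)\otimes\bar{\mathbb Q}_p$ is a sum of Hecke eigenspaces belonging to a finite set $\Sigma_m$ of good forms.

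*Step 2: congruences.* Suppose $t\in\mathbb T$ vanishes on every form in $\Sigma_m$. We claim that
$$e(\pi)^3\,t(\pi)\in p^mO.\tag{7}$$

Let $i=1$. By Lemma 2.1, $et$ kills $H^1(X_{U'},\mathcal A)$. By (6) and the same lemma, $e^2t$ kills $H^1(X_{U'},O/p^m)$, and hence $H^1(X_{U'},L/p^m)$. The kernel of the restriction map from $H^1(X_U,L/p^m)$ to this group is killed by $e$. To see this, pass to a Galois cover and use inflation-restriction with Lemma 2.1 for $H^0$.

So $e^3t$ kills $H^1(X_U,L)/p^m$. Applying this to a primitive $\pi$-eigenvector modulo torsion gives (7). For $i=0$ the same argument works without the factors of $e$, since $H^0$ is exact and restriction is injective.

*Step 3: the ring.* Let $R^{\rm ps}$ be the universal deformation ring of the residual pseudorepresentation of $V_\pi$ on $\Gamma_{F,S}$, in the sense of Chenevier, with determinant fixed to be $\varepsilon$. It is complete local Noetherian and topologically generated by traces [Che]. So $\mathbb T$ has dense image in it. Let $x_\pi$ be the point given by $\pi$. Let $\mathfrak a$ be the intersection of the kernels of all points given by good forms.

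Let $m$ be large. By (7), the eigensystem of $\pi$ modulo $p^m e(\pi)^{-3}$ factors through the image of $\mathbb T$ in $\prod_{\Sigma_m}\bar{\mathbb Q}_p$. It therefore factors through the local factor of this image that consists of forms congruent to $\pi$. By density, that factor is a quotient of $R^{\rm ps}/\mathfrak a$, and $x_\pi(\mathfrak a)\subset p^me(\pi)^{-3}O$. Letting $m$ grow gives $x_\pi(\mathfrak a)=0$.

Good points are Zariski dense in the Noetherian scheme $\operatorname{Spec}R^{\rm ps}/\mathfrak a$, so every irreducible component contains one. Let $\operatorname{Spec}R$ be a component through $x_\pi$, and let $x_g$ be a good point on it.

*Step 4: the module.* This is Wiles's construction. Over an algebraic closure of $\mathrm{Frac}\,R$, the pseudorepresentation comes from a representation. It is irreducible because its specialization $V_\pi$ is. Write it as $\left(\begin{smallmatrix}a&b\\b'&a'\end{smallmatrix}\right)$ in an eigenbasis $e_1,e_2$ of a complex conjugation $c$, with $ce_1=e_1$. Then
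$$a(\tau)=\tfrac12(\operatorname{tr}\tau+\operatorname{tr}c\tau)\in\tfrac12R,\qquad b(\tau)b'(\tau')=a(\tau\tau')-a(\tau)a(\tau')\in\tfrac14R .$$
Rescale the basis so that $b$ takes the value $1$. Then $\mathbf T=R[\Gamma_{F,S}]e_1\subset\frac14R^2$ is a finite module with continuous action.

For $x=x_\pi$ or $x_g$, its localization is $R_xe_1\oplus\mathfrak b e_2$, where $\mathfrak b$ is generated by the values of $b'$. By irreducibility at $x$, some $b(\tau)b'(\tau')$ is a unit in $R_x$. So $\mathfrak b$ is generated by that $b'(\tau')$. Thus the localization is free. Its fibre has the same trace as $V_\pi$, respectively $V_g$, and so is isomorphic to it. ∎

## 8. Proof of Theorem A

Put $\delta(\pi)=\dim H^1_f(F,V_\pi)+r(\pi)\in\mathbb Z/2$. We must show that $\delta(\pi)=0$. Until Step 5, assume $F\neq\mathbb Q$. Steps 1 and 2 follow Nekovář's strategy for elliptic curves [N09].

**Step 1. If $g$ is good and $r(g)\le1$, then $\delta(g)=0$.**

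If $r(g)=0$, this is Theorem B. Suppose $r(g)=1$. By (F2), and because the conductor exponent at $v_0$ is odd, there is a CM extension $K$ with $r(g\otimes\eta_K)=0$. We may assume that $g$ does not have CM by $K$.

Then $L(s,g_K)$ has a simple zero. By the Gross–Zagier formula [YZZ, Theorem 1.2], the abelian variety $A_g$ attached to $g$ has a non-torsion Heegner point over $K$. By [N07, Theorem 3.2], $A_g(K)$ has rank one over the Hecke field and the Tate–Shafarevich group of $A_g/K$ is finite. So $\dim H^1_f(K,V_g)=1$. Theorem B gives $H^1_f(F,V_g\otimes\eta_K)=0$, and hence $\dim H^1_f(F,V_g)=1$.

**Step 2. If $d$ is even and $g$ is good, then $\delta(g)=0$.**

By (F2), choose a CM extension $K$, split above $p$ and at the primes where $g$ ramifies, with $r(g\otimes\eta_K)\le1$ and $g\not\cong g\otimes\eta_K$. The twist is good, so $\delta(g\otimes\eta_K)=0$ by Step 1.

Let $\Gamma\cong\mathbb Z_p^{[F_{v_0}:\mathbb Q_p]}$ be the quotient by its torsion subgroup of the Galois group of the ring class tower of $K$ of $v_0$-power conductor. The level of $g$ is prime to the discriminant of $K/F$, and the root number in this tower is $(-1)^d=+1$. So the theorem of Cornut and Vatsal [CV, Theorem 1.4], applied to the trivial character of the torsion subgroup, gives a finite order character $\chi$ of $\Gamma$ with $L(\frac12,g_K\otimes\chi)\ne0$.

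By Theorem B(2), $H^1_f(K,V_g\otimes\chi)=0$. Apply Proposition 6.1 with $R=O[[\Gamma]]$, constant $\mathbf T$, and the universal character. It shows that $\dim H^1_f(K,V_g)$ is even. By (F2), $r(g)+r(g\otimes\eta_K)$ is also even. Thus $\delta(g)=\delta(g\otimes\eta_K)=0$.

**Step 3. If $\delta$ vanishes on all good forms over $F$, it vanishes on all Hilbert forms over $F$.**

Given $\pi$, take $S,R,\mathbf T,g$ from Proposition 7.1. Prescribe signs at infinity with $\eta_\infty(-1)=w(\pi)$. By (F2), there is a nontrivial quadratic $\eta$ with these signs, trivial at all places of $S$, such that $r(\pi\otimes\eta)=0$. By Theorem B, $\delta(\pi\otimes\eta)=0$.

Apply Proposition 6.1 to the field $K$ cut out by $\eta$, with $\boldsymbol\chi=1$ and with $S$ enlarged. It gives
$$\dim H^1_f(K,V_\pi)\equiv\dim H^1_f(K,V_g)\pmod 2.$$
By (F2), $w(\pi)w(\pi\otimes\eta)=\eta_\infty(-1)=w(g)w(g\otimes\eta)$. Therefore
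$$\delta(\pi)+\delta(\pi\otimes\eta)=\delta(g)+\delta(g\otimes\eta).$$
Both $g$ and $g\otimes\eta$ are good, so $\delta(\pi)=0$.

Steps 2 and 3 prove Theorem A for every totally real field of even degree.

**Step 4. Odd degree $d>1$.**

Let $g$ be good. By (F2), choose a nontrivial totally even $\eta$, trivial at $v_0$, with $r(g\otimes\eta)\le1$. The field $F'$ cut out by $\eta$ is totally real of even degree. So $\delta(g)+\delta(g\otimes\eta)=\delta(g_{F'})=0$. Step 1 gives $\delta(g\otimes\eta)=0$, hence $\delta(g)=0$. Now apply Step 3.

**Step 5. $F=\mathbb Q$.**

Let $F'$ be the cyclic cubic field cut out by a cubic Dirichlet character $\omega$. The functional equation shows that $L(s,\pi\otimes\omega)$ and $L(s,\pi\otimes\omega^{-1})$ have the same order at $\frac12$.

The representations $V\otimes\omega$ and $V\otimes\omega^{-1}$ are Tate duals. By (F1) and the Greenberg–Wiles formula, the difference of their Selmer dimensions is
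$$\dim H^1_f(\mathbb Q_p,V\otimes\omega)-\dim(V\otimes\omega)^{c=1}=1-1=0 .$$
Hence $\delta(\pi)=\delta(\pi_{F'})$, which vanishes by Step 4. This completes the proof of Theorem A. ∎
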